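\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathrm{T}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Popa algebras and the von Neumann algebras they generate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The von Neumann algebras generated by representations of Popa algebras are determined. A single Popa algebra, of real rank zero and stable rank one, is weakly dense in every von Neumann algebra with separable predual and no finite type I summand, and in particular in every separable II$_1$-factor. Such a factor contains a weakly dense Popa algebra with unique trace if and only if it embeds into $R^\omega$. It contains a weakly dense exact Popa algebra if and only if it is weakly exact. For the last statement we prove that every weakly exact von Neumann algebra with separable predual has a weakly dense exact C$^*$-subalgebra.
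\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An approximation property of a C$^*$-algebra usually leaves a mark on the von Neumann algebras that it generates. Nuclear algebras generate injective ones, and exact algebras generate weakly exact ones. In \cite{Po} Popa introduced a local finite dimensional approximation property, modelled on a characterization of the hyperfinite II$_1$-factor $R$, and asked what mark this property leaves.

\begin{defn}
A \emph{Popa algebra} is a simple, separable, unital C$^*$-algebra $A$ with the following property. Given a finite set $\mathfrak F\subset A$ and $\eps>0$, there is a nonzero finite dimensional subalgebra $F\subset A$, with unit $e$, such that $\|[e,x]\|<\eps$ and $\operatorname{dist}(exe,F)<\eps$ for all $x\in\mathfrak F$. We exclude matrix algebras, so our Popa algebras are infinite dimensional.
\end{defn}

Popa algebras are quasidiagonal, and Popa showed that they include all infinite dimensional simple, separable, unital, quasidiagonal C$^*$-algebras of real rank zero. He asked whether $R$ is the only II$_1$-factor that their traces can produce \cite[Remark 3.4.2]{Po}. N.~Brown answered this by constructing one Popa algebra which produces every McDuff factor \cite[Theorem 5.3.3]{Br}. Brown and Dykema then found weakly dense Popa algebras in the interpolated free group factors $L(\mathbb F_s)$ with $1<s<\infty$ \cite{BD}. To our knowledge no other factors without the McDuff property have been treated. The cases of $L(\mathbb F_\infty)$ and of factors with property T are left open in \cite[Section 6.7, Question 3]{Br}.

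In this paper we describe all the von Neumann algebras that occur. We also say which ones occur when the Popa algebra is required to have a unique trace, or to be exact. Throughout, II$_1$-factors other than the ultrapower $R^\omega$ have separable predual.

\vspace{2mm}
\noindent 1.1. {\bf Representations of Popa Algebras}

A von Neumann algebra with a finite type I summand has a finite dimensional representation, so it contains no Popa algebra unitally. This is the only obstruction, and one algebra serves in all other cases.

\begin{mainthm}\label{A}
There is a Popa algebra $\mathcal P$, with real rank zero, stable rank one and Blackadar's fundamental comparison property, such that every von Neumann algebra with separable predual and no finite type I summand contains a weakly dense unital copy of $\mathcal P$. In particular, every II$_1$-factor is isomorphic to $\pi_\tau(\mathcal P)''$ for some trace $\tau$.
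\end{mainthm}

Ozawa recently proved that $R$ is not quasidiagonal \cite{Oz2}, so that no II$_1$-factor is. By Theorem \ref{A}, all of them are nevertheless generated by the same simple quasidiagonal C$^*$-algebra.

\vspace{2mm}
\noindent 1.2. {\bf Popa Algebras with Few Traces}

Popa also asked whether a Popa algebra with \emph{unique} trace must produce $R$. Brown gave counterexamples in \cite[Theorem 6.2.7]{Br} and \cite{Br2}, but the factors arising there are not prescribed in advance. There is a necessary condition. A Popa algebra has an amenable trace, and the GNS algebra of an amenable trace embeds into $R^\omega$. By \cite{JNVWY} this is a real restriction. We show that there is no other.

\begin{mainthm}\label{B}
Let $M_1,\dots,M_k$ be II$_1$-factors. There is a Popa algebra $A$ with exactly $k$ extreme traces $\tau_1,\dots,\tau_k$ and with $\pi_{\tau_i}(A)''\cong M_i$ for all $i$ if and only if at least one $M_i$ embeds into $R^\omega$. In that case $A$ can be chosen with real rank zero, stable rank one and the fundamental comparison property.
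\end{mainthm}

So a II$_1$-factor comes from a Popa algebra with unique trace exactly when it embeds into $R^\omega$, and two extreme traces always suffice. Theorem \ref{B} is a special case of Theorem \ref{thm:simplex}, which allows an arbitrary trace simplex.

\vspace{2mm}
\noindent 1.3. {\bf Exact Popa Algebras}

Brown showed that a McDuff factor with a weakly dense exact C$^*$-subalgebra has a weakly dense exact Popa algebra (see the proof of \cite[Theorem 5.3.6]{Br}). We remove the McDuff hypothesis, and we replace the other hypothesis by the intrinsic notion of weak exactness, due to Kirchberg \cite{Ki2}.

\begin{mainthm}\label{C}
A von Neumann algebra with separable predual contains a weakly dense exact Popa algebra if and only if it is weakly exact and has no finite type I summand.
\end{mainthm}

It is known that a von Neumann algebra with a weakly dense exact C$^*$-subalgebra is weakly exact. As far as we know the converse has remained open; see \cite{Oz1} and \cite[Chapter 14]{BO} for background. Theorem \ref{C} requires that converse, and we prove it.

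\begin{mainthm}\label{D}
Every weakly exact von Neumann algebra with separable predual contains a weakly dense exact C$^*$-subalgebra.
\end{mainthm}

\vspace{2mm}
\noindent 1.4. {\bf Methods and Applications}

The inductive limits of Section \ref{sec:basic} descend from those of Goodearl \cite{Go}, Dadarlat \cite{Da2}, Brown \cite{Br} and Brown--Dykema \cite{BD}. The new point is to work with corners of one algebra and to use the identity representation with multiplicity one. The device of placing finite dimensional representations in small corners appears, for universal C$^*$-algebras, in \cite[Proposition 5.1.1]{Br}. Section \ref{sec:cover} uses a variant of the trace-kernel extension (cf.\ \cite{Sc}) to control the traces.

Theorem \ref{D} is proved in Section \ref{sec:exact}, and its proof is independent of Sections \ref{sec:basic}--\ref{sec:reps}. It starts from Ozawa's local characterization of weak exactness \cite{Oz1}. Ding and Peterson \cite{DP} earlier recast that characterization as a relative form of nuclearity of the inclusion into $B(H)$, and we use it in the same spirit. We combine it with quasicentral approximate units and Voiculescu's theorem that cones are quasidiagonal \cite{Vo}. These two tools have been used together before in approximation arguments, for instance in \cite{BCW}.

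Section \ref{sec:appl} derives characterizations of embeddability and of weak exactness in terms of norm approximations, and Section \ref{sec:questions} lists what we have not been able to decide.

\section{Notation, conventions and useful facts}

Apart from ideals and hereditary subalgebras, all C$^*$-algebras are unital. A \emph{trace} is a tracial state, and $\T(A)$ is the set of traces on $A$. We write $\tau$ also for the functional $\tau\otimes\Tr$ on $M_k(A)$. Murray--von Neumann subequivalence of projections is written $p\precsim q$. The CAR algebra is $\cU$, its trace is $\tr$, and $\omega$ is a fixed free ultrafilter on $\mathbb N$. A von Neumann algebra with no finite type I summand contains $\cU$ unitally, by repeated halving.

If an inductive system has connecting maps $\Phi_n:A_n\to A_{n+1}$, then $\Phi_{l,n}:A_n\to A_l$ denotes their composition and $\Phi_{\infty,n}$ the map into the limit. We abbreviate ``residually finite dimensional'' to RFD. A separable C$^*$-algebra is \emph{MF} if it embeds into $\prod M_{d(k)}/\bigoplus M_{d(k)}$ for some integers $d(k)$ \cite{BK}. The embedding can then be taken unital.

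\begin{defn}
$A$ has the \emph{fundamental comparison property} if $p\precsim q$ whenever $p,q\in M_k(A)$ are projections with $\tau(p)<\tau(q)$ for all $\tau\in\T(A)$. For brevity we call $A$ \emph{tame} if it has this property, real rank zero and stable rank one.
\end{defn}

Finite von Neumann algebras are tame, and so are direct sums of two tame algebras with traces. We will use the following known results.

\begin{enumerate}
\item[(F1)] A Popa algebra is quasidiagonal, and so has a quasidiagonal, hence amenable, trace. The amenable traces form a closed face of $\T(A)$, and the GNS algebra of an amenable trace embeds into $R^\omega$ \cite[Theorem 3.1.7 and Propositions 3.3.2, 3.5.1, 3.5.3]{Br}.

\item[(F2)] Quasidiagonality passes to subalgebras and is a homotopy invariant \cite{Vo}. Hence, if $Q\subset D$ are separable and $Q$ is quasidiagonal, the mapping cylinder
\[
Z(Q,D)=\{f\in C([0,1],D): f(0)\in Q\}
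\]
is quasidiagonal. If a separable quasidiagonal algebra acts faithfully on a separable Hilbert space and contains no nonzero compact operator, then there are finite rank projections increasing to $1$ which asymptotically commute with it in norm \cite[Chapter 7]{BO}.

\item[(F3)] An algebra $A\subset B(H)$ is exact if and only if the inclusion is a point-norm limit of u.c.p.\ maps which factor, by u.c.p.\ maps, through matrix algebras. Exactness passes to subalgebras, quotients, inductive limits, semisplit extensions and tensor products with $C[0,1]$ \cite{Ki1,BO}.

\item[(F4)] Real rank zero passes to hereditary subalgebras, and an algebra of real rank zero has an approximate unit of projections. An extension has real rank zero if the ideal and the quotient do and projections lift \cite{BP}.

\item[(F5)] A unital C$^*$-algebra of real rank zero with no finite dimensional representations contains a simple infinite dimensional AF algebra as a unital subalgebra. This is a theorem of Elliott and R{\o}rdam \cite{ER}.
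\end{enumerate}

The first lemma is a standard separability argument.

\begin{lem}\label{lem:sep}
Let $C$ be a C$^*$-algebra with a trace, and let $S\subset C$ be countable. There is a separable unital subalgebra $C_0\supset S$ such that every trace on $C_0$ extends to a trace on $C$. If $C$ has real rank zero, or is tame, then $C_0$ can be chosen with the same property.
\end{lem}

\begin{proof}
For self-adjoint $a\in C$, the distance from $a$ to the real span of the commutators $x^*x-xx^*$ equals $\max_{\tau\in\T(C)}|\tau(a)|$ \cite{CP}. Build separable unital subalgebras $S\subset C_1\subset C_2\subset\cdots$ as follows. For each $a$ in a countable dense set of self-adjoint elements of $C_n$, put into $C_{n+1}$ countably many elements whose commutators realize this distance. When $C$ has the relevant properties, also put in
\begin{itemize}
\item invertible, and invertible self-adjoint, approximants to countable dense sets of elements, and of self-adjoint elements, of $C_n$;
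\item the entries of a partial isometry witnessing $p\precsim q$, whenever this relation holds over $C$ and $p,q$ belong to a fixed countable dense set of projections in $M_k(C_n)$.
\end{itemize}
Let $C_0$ be the closure of the union. Any $\sigma\in\T(C_0)$ satisfies $|\sigma(a)|\le\max_{\T(C)}|\tau(a)|$ for self-adjoint $a\in C_0$. Adding a large scalar to $a$ gives $\sigma(a)\le\max_{\T(C)}\tau(a)$. By the Hahn--Banach theorem, $\sigma$ lies in the compact convex set of restrictions of traces on $C$. The rank conditions are clear. Comparison passes to $C_0$ because traces on $C$ restrict to $C_0$ and close projections are equivalent.
\end{proof}

\begin{lem}\label{lem:MF}
Let $E$ be a separable MF algebra and $V\subset E$ a unital AF subalgebra. Then $E$ is the limit of separable RFD algebras $E_m$ with surjective connecting maps $\kappa_m$. Moreover, there are finite dimensional unital subalgebras $V_m\subset E_m$ such that $\kappa_m$ embeds $V_m$ into $V_{m+1}$ and the images of the $V_m$ in $E$ have dense union in $V$. If $E$ is exact and quasidiagonal, the $E_m$ can be chosen exact.
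\end{lem}

\begin{proof}
Embed $E$ unitally in $\prod M_{d(k)}/\bigoplus M_{d(k)}$, let $\widetilde E$ be its preimage in the product, and let $E_m$ be the image of $\widetilde E$ in $\prod_{k\ge m}M_{d(k)}$. Then $E=\varinjlim E_m$.

Write $V$ as the closure of an increasing union of finite dimensional unital subalgebras. By the usual perturbation of matrix units, each of these lifts unitally to some $E_m$. Two lifts of the same algebra are, far enough out, conjugate by a sequence of unitaries tending to $1$. So each lift can be chosen to extend the previous one, after increasing $m$. Now pass to a subsequence.

If $E$ is quasidiagonal, the embedding can be chosen with a u.c.p.\ lift. If $E$ is also exact, then $\widetilde E$ and its quotients are exact by (F3).
\end{proof}

The next lemma does the work which is done in \cite{Br} by an approximate intertwining.

\begin{lem}\label{lem:dense}
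Let $A=\varinjlim(A_n,\Phi_n)$, with unital connecting maps. Let $P_1\le P_2\le\cdots$ be projections in a von Neumann algebra $N$, with supremum $P$. Suppose that $\rho_n:A_n\to P_nNP_n$ are unital $*$-homomorphisms with weakly dense range, and that
\[
\rho_{n+1}(\Phi_n(x))-\rho_n(x)\in(P_{n+1}-P_n)N(P_{n+1}-P_n),\qquad x\in A_n .
\]
Then the strong limits $\hat\rho(\Phi_{\infty,n}(x))=\lim_l\rho_l(\Phi_{l,n}(x))$ define a unital $*$-homomorphism $\hat\rho:A\to PNP$ with weakly dense range.
\end{lem}

\begin{proof}
The operators $\rho_l(\Phi_{l,n}(x))$ are the partial sums of a bounded block diagonal series. So they converge $*$-strongly, and the limit is multiplicative in $x$. Let $y\in P_mNP_m$ be a contraction. For any $n\ge m$, Kaplansky's theorem gives contractions $x\in A_n$ with $\rho_n(x)$ as strongly close to $y$ as we like. The difference $\hat\rho(\Phi_{\infty,n}(x))-\rho_n(x)$ is a contraction in $(P-P_n)N(P-P_n)$, so it is strongly small when $n$ is large. Hence the weak closure of $\hat\rho(A)$ contains every $P_mNP_m$.
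\end{proof}

\section{A construction of Popa algebras}\label{sec:basic}

Here is the main technical result on Popa algebras. It should be compared with \cite[Theorem 5.3.1]{Br}, in which the von Neumann algebra is tensored with $R$.

\begin{thm}\label{thm:basic}
Let $E$ be a separable MF algebra which contains a simple infinite dimensional AF algebra $V$ as a unital subalgebra. There is a Popa algebra $A$ with the following properties.
\begin{enumerate}
\item For every unital representation $\rho$ of $E$, the algebra $\rho(E)''$ contains a weakly dense unital copy of $A$.
\item There is an affine homeomorphism $\tau\mapsto\hat\tau$ from $\T(E)$ onto $\T(A)$ such that $\pi_{\hat\tau}(A)''\cong\pi_\tau(E)''$, by a trace preserving isomorphism.
\item If $E$ has real rank zero, or is tame, then the same is true of $A$.
\end{enumerate}
If $E$ is exact and quasidiagonal, then $A$ can be chosen exact.
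\end{thm}

We explain the idea first. The connecting maps in \cite{Br} have the form $x\mapsto\diag(x,\dots,x,\pi(x))$, where $\pi$ is a finite dimensional representation. The repetitions of $x$ make the block $\pi(x)$ small in trace, but they also create the tensor factor $R$. If $x$ is written only once, no tensor factor appears, but a block of scalar matrices is then at least as large as $x$ itself.

The subalgebra $V$ removes this difficulty, because it supplies matrix algebras that are very small compared with the unit of $E$. We start with a corner $p_1Ep_1$. At each step we put a finite dimensional representation of the current corner into a part of $V$ not yet used, and we enlarge the corner to include it. The corners exhaust $E$ in every trace, so the weak closure is neither more nor less than that of $E$.

\begin{proof}[Proof of Theorem \ref{thm:basic}]
\emph{The inductive system.} Take $E_m$, $\kappa_m$ and $V_m$ from Lemma \ref{lem:MF}. We identify $V_m$ with its images in the later $E_l$ and in $E$.

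Let $r\in V_m$ be a nonzero projection and $d\in\mathbb N$. Since $V$ is simple and infinite dimensional, $r$ has rank at least $2d$ in every simple summand of $V_{m'}$ once $m'$ is large. So there is a projection $q\le r$ in $V_{m'}$ whose rank in each summand is a multiple of $d$, is less than that of $r$, and is at least half that of $r$. It follows that
\begin{equation}\label{eq:half}
\begin{gathered}
q\text{ is full in }V_{m'},\qquad qV_{m'}q\text{ contains }M_d\text{ unitally},\\
r-q\neq0,\qquad \tau(r-q)\le\tfrac12\tau(r)\quad\text{for all }\tau\in\T(V_{m'}).
\end{gathered}
\end{equation}

Apply this with $r=1$ and $d=1$, call the resulting projection $p_1$, and renumber so that $p_1\in V_1$. Suppose that $p_n\in V_n$ has been chosen, with $p_n\ne1$. Put $A_n=p_nE_np_n$ and fix a dense sequence $(x_{n,i})_i$ in $A_n$. As $A_n$ is RFD, there is a unital $*$-homomorphism $\pi_n:A_n\to M_{d(n)}$ with
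\begin{equation}\label{eq:norming}
\|\pi_n(\Phi_{n,j}(x_{j,i}))\|\ge\tfrac12\|\Phi_{n,j}(x_{j,i})\|,\qquad i,j\le n .
\end{equation}
Apply \eqref{eq:half} with $r=1-p_n$ and $d=d(n)$ to get a projection $q_n$. Delete intermediate terms of the system $(E_m)$ so that $q_n\in V_{n+1}$, and regard $M_{d(n)}$ as a unital subalgebra of $q_nV_{n+1}q_n$. Put $p_{n+1}=p_n+q_n$ and define a unital $*$-homomorphism
\[
\Phi_n:A_n\to A_{n+1}=p_{n+1}E_{n+1}p_{n+1},\qquad \Phi_n(x)=\kappa_n(x)+\pi_n(x).
\]
Let $A=\varinjlim(A_n,\Phi_n)$. If the $E_n$ are exact, so is $A$.

We record two consequences of the construction. First,
\begin{equation}\label{eq:small}
\tau(1-p_n)\le2^{-n}\quad\text{for every trace $\tau$ on $V_n$, and so for every trace on $E_n$ or $E$.}
\end{equation}
Second, for $l\ge n$ and $x\in A_n$,
\begin{equation}\label{eq:split}
\Phi_{l,n}(x)=\kappa_{l,n}(x)+\sigma_{l,n}(x),
\end{equation}
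where $\sigma_{l,n}=\sum_{j=n}^{l-1}\pi_j\circ\Phi_{j,n}$ is a unital $*$-homomorphism into the finite dimensional algebra $(p_l-p_n)V_l(p_l-p_n)$. We write $x^{[l]}=\kappa_{\infty,l}(\Phi_{l,n}(x))\in p_lEp_l$.

\smallskip
\emph{$A$ is a Popa algebra.} A nonzero closed ideal $I\subset A$ contains an element $\Phi_{\infty,j}(x)$ of norm one. Choose $i$ with $\|x-x_{j,i}\|<1/4$, and let $n\ge i,j$. By \eqref{eq:norming},
\[
\|\pi_n(\Phi_{n,j}(x))\|\ge\tfrac38-\tfrac14>0 .
\]
So $q_n\Phi_{n+1,j}(x)$ is a nonzero element of $M_{d(n)}$, and $I$ contains $\Phi_{\infty,n+1}(q_n)$. The projection $q_n$ is full in $V_{n+1}$, hence in $A_{n+1}$. Thus $I=A$, and $A$ is simple.

The projections $p_1,q_1,\dots,q_{l-1}$ are orthogonal and full in $A_l$, so $A$ is infinite dimensional. Finally, $q_n$ commutes with $\Phi_n(A_n)$ and compresses it into $M_{d(n)}$. The nonzero algebras $\Phi_{\infty,n+1}(M_{d(n)})$ therefore give Popa's approximation property.

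\smallskip
\emph{Proof of (1).} Put $N=\rho(E)''$, $P_n=\rho(p_n)$ and $\rho_n=\rho\circ\kappa_{\infty,n}|_{A_n}$. Lemma \ref{lem:dense} gives a unital $*$-homomorphism $\hat\rho:A\to PNP$ with weakly dense range, and it is injective because $A$ is simple. It remains to see that $P$ is equivalent to $1$ in $N$, so that $PNP\cong N$.

If $N$ is finite, every normal trace vanishes on $1-P$ by \eqref{eq:small}, so $P=1$. Suppose that $N$ is properly infinite. Since $p_1$ is full, $1$ is subequivalent to a finite multiple of $P_1$. Hence $P_1$ is properly infinite, and $1\precsim P_1\le P$. In general $N$ is the direct sum of a finite and a properly infinite algebra.

\smallskip
\emph{Proof of (2).} Let $\tau\in\T(E)$ and take $\rho=\pi_\tau$ above, so that $P=1$. Let $\hat\tau$ be the composition of $\hat\rho$ with the normal extension of $\tau$. Since $\hat\rho$ has dense range, $\pi_{\hat\tau}(A)''\cong\pi_\tau(E)''$, and the isomorphism preserves the traces. By \eqref{eq:small},
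\begin{equation}\label{eq:trace}
|\hat\tau(\Phi_{\infty,n}(x))-\tau(x^{[l]})|\le2^{-l}\|x\|,\qquad x\in A_n,\ l\ge n .
\end{equation}
So $\tau\mapsto\hat\tau$ is affine and continuous. Given $y\in E$, lift $p_nyp_n$ to $x_n\in A_n$ with $\|x_n\|\le\|y\|$. Then $\tau(y)=\lim_n\hat\tau(\Phi_{\infty,n}(x_n))$ for every $\tau$, so the map is injective.

Now let $\gamma\in\T(A)$. As $p_l$ is full in $E_l$, the trace $\gamma\circ\Phi_{\infty,l}$ on $A_l$ is the restriction of $c_l\tau_l$ for some $\tau_l\in\T(E_l)$, where $c_l=1/\tau_l(p_l)$. By \eqref{eq:small}, $c_l\to1$. Define $\tau\in\T(E)$ by
\[
\tau(\kappa_{\infty,k}(y))=\lim_{l\to\omega}\tau_l(\kappa_{l,k}(y)),\qquad y\in E_k .
\]
For $x\in A_n$ and $n\le k\le l$, formulas \eqref{eq:small} and \eqref{eq:split} give
\[
|\tau_l(\Phi_{l,n}(x))-\tau_l(\kappa_{l,k}(\Phi_{k,n}(x)))|\le2^{-k}\|x\| .
\]
Letting $l\to\omega$ we obtain $|\gamma(\Phi_{\infty,n}(x))-\tau(x^{[k]})|\le2^{-k}\|x\|$. By \eqref{eq:trace}, $\gamma=\hat\tau$. Thus the map is a continuous bijection of compact Hausdorff spaces.

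\smallskip
\emph{Proof of (3).} Suppose that $E$ has real rank zero, and let $x\in A_n$ be self-adjoint. Then $\kappa_{\infty,n}(x)$ is within $\eps$ of an invertible self-adjoint element of $p_nEp_n$. Hence, for large $l$, $\kappa_{l,n}(x)$ is within $\eps$ of an invertible self-adjoint element of $p_nE_lp_n$. The other summand in \eqref{eq:split} lies in a finite dimensional algebra, so it has such an approximation too. Thus $A$ has real rank zero. Stable rank one passes to full corners, and the same argument without the word ``self-adjoint'' shows that it passes from $E$ to $A$.

Suppose that $E$ has the fundamental comparison property, and consider two projections over $A$ whose traces are strictly ordered. Up to equivalence they come from projections $e,f\in M_k(A_n)$. By compactness of $\T(A)$ and \eqref{eq:trace}, there is $l$ such that
\[
\tau\big(e^{[l]}+1_k\otimes(1-p_l)\big)<\tau(f^{[l]})\qquad\text{for all }\tau\in\T(E).
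\]
Comparison in $E$ shows that for large $j$ we have, in $M_k(E_j)$,
\[
\Phi_{j,n}(e)\le\kappa_{j,l}(\Phi_{l,n}(e))+1_k\otimes(1-p_l)\precsim\kappa_{j,l}(\Phi_{l,n}(f))\le\Phi_{j,n}(f).
\]
The two outer projections lie in the corner $M_k(A_j)$, so they are comparable there.
\end{proof}

\section{MF algebras with prescribed traces}\label{sec:cover}

Every separable C$^*$-algebra is a quotient of an MF algebra, for instance of $C^*(\mathbb F_\infty)$. Such a cover has many unwanted traces. We now find one which has none.

\begin{thm}\label{thm:cover}
Let $B$ be a separable C$^*$-algebra which admits a unital $*$-homomorphism $\theta:B\to R^\omega$. There are a separable MF algebra $E$ and a surjective $*$-homomorphism $\beta:E\to B$ such that every trace on $E$ factors through $\beta$. If $B$ has real rank zero, or is tame, then $E$ can be chosen with the same property.
\end{thm}

The algebra $E$ will consist of sequences in the CAR algebra which converge in two ways at once. Convergence in an irreducible representation remembers an element $b\in B$. Convergence in trace to $\theta(b)$ prevents the sequences from carrying a new trace.

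\begin{proof}
Let $\cU_\omega$ be the norm ultrapower of $\cU$, with its limit trace $\tr_\omega$. Countably many elements of $\cU_\omega$ can be represented by sequences whose $n$-th terms all lie in one matrix subalgebra of $\cU$. Hence separable subalgebras of $\cU_\omega$ are MF. It also follows that we may take spectral projections and unitary polar decompositions coordinatewise. In particular $\cU_\omega$ has real rank zero, and it and its corners have stable rank one.

Let $B$ act faithfully on a separable infinite dimensional Hilbert space $H$, and let $\rho$ be an irreducible representation of $\cU$ on $H$. Regard $\cU$ as a weakly dense subalgebra of $R$. Let $\cE$ be the set of $x=(x_n)\in\cU_\omega$ for which there is $b\in B$ such that
\[
\lim_{n\to\omega}\rho(x_n)=b\quad\text{$*$-strongly},\qquad\text{and}\qquad(x_n)\text{ represents }\theta(b)\text{ in }R^\omega .
\]
This is a unital C$^*$-subalgebra of $\cU_\omega$, and $\beta(x)=b$ defines a $*$-homomorphism $\cE\to B$. The representation $\rho$ is disjoint from the trace representation, so $\cU$ is weakly dense in $B(H)\oplus R$. Applying Kaplansky's theorem in each coordinate shows that $\beta$ is surjective.

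Let $J=\ker\beta$. Choose a faithful normal state $\varphi$ on $B(H)$, put $\psi=\frac12(\varphi\circ\rho+\tr)$, and let $\psi_\omega$ be the limit state on $\cU_\omega$. Then
\[
J=\{x\in\cU_\omega:\psi_\omega(x^*x)=\psi_\omega(xx^*)=0\},
\]
and $M_k(J)$ is described in the same way by $\psi_\omega\otimes\Tr$. So $J$ is a hereditary subalgebra of $\cU_\omega$, and it has real rank zero by (F4). We need two facts about the extension $0\to J\to\cE\to B\to0$.

\smallskip
\emph{(a) Projections and invertible elements lift.} Let $x\in\cE$ be a self-adjoint lift of a projection, so that $x-x^2\in J$. Let $p\in\cU_\omega$ be the projection obtained by applying $\chi_{(1/2,\infty)}$ coordinatewise. Then $(p-x)^2\le4(x-x^2)^2$. So $p-x\in J$, and $p\in\cE$ is the required lift.

Let $y\in\cE$ lift a unitary, and write $y=v|y|$ with $v\in\cU_\omega$ unitary. The elements $1-|y|$ and $1-|y^*|$ lie in $J$, and
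\[
v-y=v(1-|y|)=(1-|y^*|)v .
\]
Hence $v-y\in J$, and $v\in\cE$ is a unitary lift. By polar decomposition, all invertible elements of $B$ lift to invertible elements.

\smallskip
\emph{(b) Let $j\in M_k(J)$ and $q\in M_k(\cU_\omega)$ be projections with $\tr_\omega(q)>0$. Then $j$ is equivalent in $M_k(J)$ to a subprojection of $q$.} Represent $j$ and $q$ by projections $j_n$ and $q_n$. Since $\tr(j_n)\to0$ along $\omega$, the projection $q_n$ dominates $m_n$ orthogonal projections equivalent to $j_n$, where $m_n\to\infty$ along $\omega$. One of them, say $j_n'$, satisfies $(\psi\otimes\Tr)(j_n')\le k/m_n$. Thus $j'=(j_n')$ lies in $M_k(J)$. It is equivalent to $j$ in $M_k(\cU_\omega)$, and the partial isometry belongs to the hereditary subalgebra $M_k(J)$.

\smallskip
Since $\tr_\omega$ vanishes on $J$, we can apply (b) repeatedly. So each projection in $J$ has arbitrarily many orthogonal copies in $J$. Every trace on $\cE$ therefore vanishes on the projections of $J$, and so on $J$.

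If $B$ has real rank zero, so does $\cE$, by (a) and (F4). Suppose that $B$ is tame, and let $x\in\cE$. To approximate $x$ by invertible elements we may assume that $\beta(x)$ is invertible. By (a) we may then assume that $x=1+y$ with $y\in J$. After another small perturbation $y=jyj$ for some projection $j\in J$. The corner $jJj=j\cU_\omega j$ has stable rank one, and this gives the approximation.

Next let $p,q\in M_k(\cE)$ be projections with $\tau(p)<\tau(q)$ for all $\tau\in\T(\cE)$. Then $\beta(p)\precsim\beta(q)$. Lift the partial isometry to an element $y=qyp$, so that $p-y^*y\in pM_k(J)p$. By (F4) there is a projection $j\le p$ in $M_k(J)$ with
\[
\|(p-j)(p-y^*y)(p-j)\|<1 .
\]
The polar decomposition of $y(p-j)$ gives $w\in M_k(\cE)$ with $w^*w=p-j$ and $ww^*\le q$. As $\tr_\omega$ restricts to a trace on $\cE$, we have $\tr_\omega(q-ww^*)=\tr_\omega(q)-\tr_\omega(p)>0$. By (b), $j\precsim q-ww^*$. Hence $p\precsim q$, and $\cE$ is tame.

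Finally, apply Lemma \ref{lem:sep} to $\cE$ and to lifts of a countable dense subset of $B$. We get a separable algebra $E\subset\cE$ with $\beta(E)=B$ and with the required regularity. It is MF. Each of its traces extends to $\cE$, and so vanishes on $E\cap J$.
\end{proof}

\section{Representations of Popa algebras}\label{sec:reps}

The last two sections combine to describe the traces and GNS algebras of all Popa algebras of real rank zero.

\begin{thm}\label{thm:simplex}
For a separable C$^*$-algebra $B$ of real rank zero, the following are equivalent.
\begin{enumerate}
\item There are a Popa algebra $A$ and an affine homeomorphism $\tau\mapsto\hat\tau$ from $\T(B)$ onto $\T(A)$ such that $\pi_{\hat\tau}(A)''\cong\pi_\tau(B)''$ for all $\tau$.
\item $B$ has no finite dimensional representations, and $\pi_\tau(B)''$ embeds into $R^\omega$ for some trace $\tau$.
\end{enumerate}
In this case $A$ can be chosen to have real rank zero, to be tame if $B$ is, and to embed as a weakly dense unital subalgebra of $\rho(B)''$ for every unital representation $\rho$ of $B$.
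\end{thm}

\begin{proof}
(1) $\Longrightarrow$ (2). No trace on $A$ has a finite dimensional GNS algebra, since $A$ is simple and infinite dimensional. The second assertion is (F1).

(2) $\Longrightarrow$ (1). Let $\beta:E\to B$ be given by Theorem \ref{thm:cover}, with $E$ of real rank zero, and tame if $B$ is. Then $\beta$ identifies the trace simplices and the GNS algebras of $E$ and $B$. A finite dimensional representation of $E$ would give a trace, and so would factor through $B$. Hence $E$ has none. By (F5), Theorem \ref{thm:basic} applies to $E$, and it gives all the assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By (F1), a Popa algebra has an amenable trace which is extreme in its trace simplex. The corresponding factor embeds into $R^\omega$. This proves necessity.

For sufficiency, apply Lemma \ref{lem:sep} to the tame algebra $C=M_1\oplus\dots\oplus M_k$. Take for $S$ a countable weakly dense set containing the central projections and generators of a unital copy of $\cU$. The resulting algebra $B$ is tame and has no finite dimensional representations. Its traces are the restrictions of those of $C$. So it has exactly $k$ extreme traces, and their GNS algebras are $M_1,\dots,M_k$. Now apply Theorem \ref{thm:simplex}.
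\end{proof}

A properly infinite algebra does not have stable rank one, so Lemma \ref{lem:sep} will not produce a tame subalgebra of it. For these algebras we use Dadarlat's construction \cite{Da2}.

\begin{lem}\label{lem:infinite}
There is a tame Popa algebra $L$ which embeds as a weakly dense unital subalgebra of every properly infinite von Neumann algebra with separable predual.
\end{lem}

\begin{proof}
The algebra $G=C^*(\mathbb F_\infty)$ is RFD \cite{Ch}. Put $k(1)=1$ and $L_n=M_{k(n)}(G)$. Inductively choose unital representations $\pi_n:L_n\to M_{d(n)}$ with $d(n)\ge nk(n)$ which satisfy \eqref{eq:norming} for dense sequences in the $L_j$. Put $k(n+1)=k(n)+d(n)$ and $\Phi_n(x)=\diag(x,\pi_n(x))$. Let $L$ be the limit. As in Section \ref{sec:basic}, $L$ is a Popa algebra, with the units $e_n$ of the scalar blocks $M_{d(n)}$ as the approximately central projections.

We check that $L$ is tracially AF. Let $a\in L$ be positive and nonzero. Some nonzero positive $a_0\in L_j$ is Cuntz subequivalent to $a$, and $\pi_n(\Phi_{n,j}(a_0))\ne0$ for some $n$. So a rank one scalar projection $f\in M_{k(n+1)}$ is equivalent to a projection in $\overline{aLa}$. For large $l$, the image of $f$ in $M_{k(l+1)}$ has rank $k(l+1)/k(n+1)\ge k(l)$. Hence $1-e_l\precsim f$, as required. Simple unital tracially AF algebras are tame, by results of Lin \cite[Sections 3.6 and 3.7]{Li}.

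Let $N$ be properly infinite with separable predual, and let $\rho:G\to N$ be unital with weakly dense range. Apply Lemma \ref{lem:dense} to the maps $\mathrm{id}\otimes\rho$ from $M_{k(n)}(G)$ to the upper left corners $M_{k(n)}(N)$ of $B(\ell^2)\bar\otimes N$. This shows that $L$ embeds with weakly dense range in $B(\ell^2)\bar\otimes N\cong N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $C=\prod_\lambda N_\lambda$, where the $N_\lambda$ represent all isomorphism classes of type II$_1$ von Neumann algebras with separable predual. This is a von Neumann algebra of type II$_1$, so it is tame and contains $\cU$ unitally. Choose a weakly dense sequence in the unit ball of each $N_\lambda$, and assemble these into one sequence in $C$. Lemma \ref{lem:sep} gives a separable tame algebra $B_0\subset C$ which contains this sequence and $\cU$.

Put $B=B_0\oplus L$. This algebra is tame and has no finite dimensional representations. It has a trace whose GNS algebra is $R$, because $R$ is one of the $N_\lambda$. A von Neumann algebra with separable predual and no finite type I summand is the direct sum of some $N_\lambda$ and a properly infinite algebra, where one of the two may be absent. It is therefore generated by a unital representation of $B$. Theorem \ref{thm:simplex} now supplies $\mathcal P$.
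\end{proof}

\section{Weakly exact von Neumann algebras and exact Popa algebras}\label{sec:exact}

Recall that a von Neumann algebra $N$ is \emph{weakly exact} if the following holds for every C$^*$-algebra $B$ and ideal $J\subset B$. Whenever a representation of $N\otimes B$ is normal on $N$ and vanishes on $N\otimes J$, the induced representation of $N\odot(B/J)$ is continuous for the minimal norm. If $N$ has a weakly dense exact C$^*$-subalgebra, then $N$ is weakly exact \cite{Ki2}, \cite[Section 14.1]{BO}. In the other direction we use only the following result; see also \cite[Section 14.2]{BO}.

\begin{thm}[Ozawa \cite{Oz1}]\label{thm:ozawa}
Let $N$ be weakly exact, with separable predual, and let $\mathcal S\subset N$ be a finite dimensional operator system. There are nets of u.c.p.\ maps $\phi_i:\mathcal S\to M_{n(i)}$ and $\psi_i:\phi_i(\mathcal S)\to N$ such that $\psi_i(\phi_i(x))\to x$ $\sigma$-weakly for all $x\in\mathcal S$.
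\end{thm}

We prove Theorem \ref{D} in a relative form. The case $Q=\C1$ is Theorem \ref{D} itself.

\begin{thm}\label{thm:relative}
Let $N$ be a weakly exact von Neumann algebra with separable predual, and let $Q\subset N$ be a separable, exact, quasidiagonal, unital C$^*$-subalgebra. Then $Q$ is contained in a separable exact C$^*$-subalgebra of $N$ which is weakly dense.
\end{thm}

Here is the idea. The errors in Theorem \ref{thm:ozawa} are small only in the strong topology, but they lie in $N$. They can therefore be made small in norm by multiplying with a positive contraction $h\in N$ which is strongly close to $1$ and almost commutes with a given set of generators. Multiplying the generators by $h$ replaces the algebra they generate by an approximate image of its cone. Cones are quasidiagonal, so the factorization through matrices can be made almost multiplicative. Its first map can then be added to the generators as a direct summand. Finally, a cone is invariant under rescaling, so later steps of the same kind do not spoil what has been achieved.

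We need some notation. Take variables $X_1,X_2,\dots$ of degree one and $Y_1,Y_2,\dots$ of degree zero. Let $W_n$ be the finite set of words of length at most $n$ in $X_1,\dots,X_n,Y_1,\dots,Y_n$, including the empty word. A \emph{tuple} $a$ assigns to each variable a self-adjoint contraction on a separable Hilbert space $H_a$. We write $w(a)$ for the value of a word $w$, and $C^*(a)$ for the unital C$^*$-algebra generated by the entries.

For $t\in[0,1]$, let $t\cdot a$ be obtained by multiplying the $X$-entries by $t$. Thus $w(t\cdot a)=t^{\deg w}w(a)$, with $0^0=1$. Put
\[
\tilde a=\bigoplus_{t\in[0,1]\cap\mathbb Q}t\cdot a .
\]
We identify $C^*(\tilde a)$ with a subalgebra of $C([0,1],C^*(a))$, in which $w(\tilde a)$ is the function $t\mapsto t^{\deg w}w(a)$.

\begin{defn}
For tuples $a$ and $b$, write $b\prec_{n,\eps}a$ if there is a u.c.p.\ map $\Theta:C^*(a)\to B(H_b)$ with $\|\Theta(w(a))-w(b)\|\le\eps$ for all $w\in W_n$.
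\end{defn}

\begin{lem}\label{lem:order}
\begin{enumerate}
\item If $c\prec_{n,\delta}b$ and $b\prec_{n,\eps}a$, then $c\prec_{n,\delta+\eps}a$.
\item The class of tuples $b$ with $b\prec_{n,\eps}a$ is closed under countable direct sums, and under entrywise strong limits on a fixed Hilbert space.
\item $a\prec_{n,0}\tilde a$. If $b\prec_{n,\eps}\tilde a$, then $\tilde b\prec_{n,\eps}\tilde a$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), extend the map defined on $C^*(b)$ to $B(H_b)$ by Arveson's theorem and compose. For (2), take the direct sum of the maps, or a point-$\sigma$-weak cluster point of them. For the first part of (3), evaluate at $1$. For the second, let $s\in[0,1]$. The formula $f(t)\mapsto f(st)$ defines an endomorphism of $C^*(\tilde a)$ which multiplies $w(\tilde a)$ by $s^{\deg w}$. Composing with it gives $s\cdot b\prec_{n,\eps}\tilde a$. Now apply (2).
\end{proof}

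Let $N$ and $Q$ be as in Theorem \ref{thm:relative}, with $N\subset B(H)$ and $H$ separable. Fix self-adjoint contractions $y_1,y_2,\dots$ which generate $Q$. Call a tuple on $H$ \emph{admissible} if its entries lie in $N$ and its $Y_i$-entry is $y_i$ for every $i$. Fix a complete metric for the strong topology on the self-adjoint part of the unit ball of $N$.

\begin{lem}\label{lem:step}
Let $a$ be admissible, $n\in\mathbb N$ and $\eps>0$. There are an admissible tuple $a'$ and a tuple $c$ on a finite dimensional Hilbert space such that
\[
a'\prec_{n,\eps}c\prec_{n,\eps}\tilde a .
\]
Moreover $a'$ differs from $a$ only in the entries $X_1,\dots,X_n$, and there by at most $\eps$ in the strong metric.
\end{lem}

\begin{proof}
\emph{Step 1: making the errors small in norm.} Let $\mathcal S$ be the operator system spanned by the $w(a)$ with $w\in W_n$. Consider the u.c.p.\ maps $\theta:N\to B(H)$ which factor through a matrix algebra and satisfy $\theta(\mathcal S)\subset N$. They form a convex set. By Theorem \ref{thm:ozawa} and Arveson's theorem, they approximate the identity on $\mathcal S$ in the point-$\sigma$-weak topology. By convexity there is a sequence $\theta_k$ of such maps with $\theta_k(x)\to x$ $*$-strongly for all $x\in\mathcal S$.

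The bounded sequences in $N$ which tend to zero $*$-strongly form an ideal $\mathcal J$ in the C$^*$-algebra of bounded $*$-strongly convergent sequences. This ideal contains $(\theta_k(x)-x)_k$ for $x\in\mathcal S$. It has an approximate unit which is quasicentral for the constant sequences \cite{Ar}. So for each $j$ there is a positive contraction $(e^{(j)}_k)_k\in\mathcal J$ such that, for all $k$ and all $w\in W_n$,
\[
\|[e^{(j)}_k,w(a)]\|<1/j,\qquad\|(1-e^{(j)}_k)(\theta_k(w(a))-w(a))\|<1/j .
\]
For each $j$ choose $k$ so large that $e^{(j)}_k$ is within $1/j$ of zero in the strong metric. Renumbering the $\theta_k$, we get positive contractions $h_k\in N$ with $h_k\to1$ strongly and
\[
\|[h_k,x]\|\to0,\qquad\|h_k(\theta_k(x)-x)\|\to0,\qquad x\in\mathcal S .
\]
By polynomial approximation, for $f\in C[0,1]$ and $x\in\mathcal S$,
\begin{equation}\label{eq:cut}
\|[f(h_k),x]\|\to0,\qquad\text{and}\qquad\|f(h_k)(\theta_k(x)-x)\|\to0\ \text{ if }f(0)=0 .
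\end{equation}
Let $a^k$ be obtained from $a$ by replacing the $X_i$-entry $x_i$ with $h_k^{1/2}x_ih_k^{1/2}$, for $i\le n$. These tuples are admissible and converge strongly to $a$. By \eqref{eq:cut},
\begin{equation}\label{eq:words}
\|w(a^k)-h_k^{\deg w}w(a)\|\to0,\qquad w\in W_n .
\end{equation}

\smallskip
\emph{Step 2: a factorization defined on the cone.} Choose $r$ with $n/r<\eps/4$. Let $f_0,\dots,f_r$ be the piecewise linear partition of unity on $[0,1]$ with $f_j(i/r)=\delta_{ij}$. Since $Q$ is exact, there is a u.c.p.\ map $\theta':Q\to B(H)$ which factors through a matrix algebra and satisfies $\|\theta'(w(a))-w(a)\|<\eps/4$ for all $w\in W_n$ of degree zero.

As $a$ is admissible, $C^*(\tilde a)\subset Z(Q,C^*(a))$. So we may define $\Theta_k:C^*(\tilde a)\to B(H)$ by
\[
\Theta_k(g)=f_0(h_k)^{1/2}\theta'(g(0))f_0(h_k)^{1/2}+\sum_{j=1}^rf_j(h_k)^{1/2}\theta_k(g(j/r))f_j(h_k)^{1/2} .
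\]
This map is u.c.p. It factors through a finite direct sum of matrix algebras, hence through a matrix algebra.

Let $w\in W_n$ have degree $m$, and put $g_m=\sum_{j=0}^r(j/r)^mf_j$. We have $f_j(0)=0$ for $j\ge1$, and the first term of $\Theta_k(w(\tilde a))$ vanishes unless $m=0$. So \eqref{eq:cut} gives
\[
\limsup_k\|\Theta_k(w(\tilde a))-g_m(h_k)w(a)\|\le\eps/4 .
\]
The function $g_m$ is the piecewise linear interpolant of $t^m$, so $|g_m(t)-t^m|\le m/r<\eps/4$. By \eqref{eq:words} we can fix $k$ so large that $a'=a^k$ is as close to $a$ as required and
\begin{equation}\label{eq:theta}
\|\Theta_k(w(\tilde a))-w(a')\|<3\eps/4,\qquad w\in W_n .
\end{equation}
Write $\Theta_k=\Psi\circ\Lambda$, with $\Lambda:C^*(\tilde a)\to M_d$ and $\Psi:M_d\to B(H)$ u.c.p.

\smallskip
\emph{Step 3: making the factorization almost multiplicative.} By (F2), $C^*(\tilde a)$ is quasidiagonal. Let it act on a separable Hilbert space $K$ by an infinite multiple of the direct sum of a faithful representation and the Stinespring dilation of $\Lambda$. Then $\Lambda(g)=v^*gv$ for an isometry $v:\C^d\to K$. By (F2) there are finite rank projections $P_l\nearrow1$ on $K$ which asymptotically commute with $C^*(\tilde a)$ in norm.

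Let $c^l$ be the tuple on $P_lK$ obtained by compressing the entries of $\tilde a$. Then $\|w(c^l)-P_lw(\tilde a)P_l\|\to0$ for each word $w$. So $c^l\prec_{n,\eps}\tilde a$ for large $l$. Choose a state $\chi_l$ on $B(P_lK)$ and define a u.c.p.\ map
\[
\Gamma_l:B(P_lK)\to M_d,\qquad\Gamma_l(y)=v^*P_lyP_lv+\chi_l(y)(1-v^*P_lv).
\]
Since $v$ has finite rank, $\|(1-P_l)v\|\to0$. Hence $\Gamma_l(w(c^l))\to\Lambda(w(\tilde a))$ in norm. By \eqref{eq:theta}, the map $\Psi\circ\Gamma_l$ witnesses $a'\prec_{n,\eps}c^l$ for large $l$. Take $c=c^l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
Choose an admissible tuple $a_1$ whose sequence of $X$-entries has every tail strongly dense in the self-adjoint part of the unit ball of $N$. Applying Lemma \ref{lem:step} repeatedly, with $\eps=2^{-n}$, we get admissible tuples $a_n$ and finite dimensional tuples $c_n$ with
\[
a_{n+1}\prec_{n,2^{-n}}c_n\prec_{n,2^{-n}}\tilde a_n .
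\]
The $X_i$-entry is not changed before the $i$-th step, and at the $n$-th step it moves by at most $2^{-n}$. So the $a_n$ converge strongly to an admissible tuple $a_\infty$, whose $X_i$-entry is within $2^{1-i}$ of that of $a_1$. Therefore $D=C^*(a_\infty)$ contains $Q$ and is weakly dense in $N$. We must show that $D$ is exact.

By parts (1) and (3) of Lemma \ref{lem:order},
\[
\tilde a_{n+1}\prec_{n,2^{-n}}\tilde c_n\prec_{n,2^{-n}}\tilde a_n .
\]
Put $\eta_n=3\cdot2^{-n}$. Since $W_n\subset W_{n+1}$, composing these relations gives
\[
a_m\prec_{n,\eta_n}\tilde c_n\quad\text{and}\quad\tilde c_m\prec_{n,\eta_n}\tilde c_n\qquad\text{for all }m>n .
\]
By Lemma \ref{lem:order}(2), also $a_\infty\prec_{n,\eta_n}\tilde c_n$. Now consider the tuples
\[
z=a_\infty\oplus\bigoplus_{m=1}^\infty\tilde c_m,\qquad z_n=\bigoplus_{m=1}^n\tilde c_m .
\]
Each summand $b$ of $z$ satisfies $b\prec_{n,\eta_n}z_n$, and hence $z\prec_{n,\eta_n}z_n$. Let $\Theta^{(n)}:C^*(z_n)\to B(H_z)$ witness this. Since $z_n$ is a direct summand of $z$, restriction gives a $*$-homomorphism $\lambda_n:C^*(z)\to C^*(z_n)$. We have
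\[
\|\Theta^{(n)}(\lambda_n(w(z)))-w(z)\|\le\eta_n,\qquad w\in W_n .
\]
So the maps $\Theta^{(n)}\circ\lambda_n$ converge in the point-norm topology to the inclusion $C^*(z)\subset B(H_z)$. The algebra $C^*(z_n)$ consists of matrix valued functions on $[0,1]$, so it is subhomogeneous and therefore nuclear. By (F3), $C^*(z)$ is exact. Its quotient $D$ is exact as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We have already noted that both conditions are necessary. Suppose that $N$ satisfies them, and fix a unital copy of $\cU$ in $N$. Theorem \ref{thm:relative} gives a separable exact weakly dense algebra $D\subset N$ containing $\cU$. Let $E=Z(\cU,D)$. It is quasidiagonal by (F2) and exact by (F3). It contains $\cU$ unitally as constant functions, and evaluation at $1$ maps it onto $D$. By Theorem \ref{thm:basic}, $N$ contains a weakly dense exact Popa algebra.
\end{proof}

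\section{Applications}\label{sec:appl}

We first sharpen the characterizations of embeddable factors in \cite[Theorem 6.3.1]{Br}. There the dense subalgebra used is $C^*(\mathbb F_\infty)$, and commutators are measured in the Hilbert--Schmidt norm.

\begin{cor}
For a II$_1$-factor $M\subset B(L^2(M))$ with trace $\tau$, the following are equivalent.
\begin{enumerate}
\item $M$ embeds into $R^\omega$.
\item $M$ contains a weakly dense Popa algebra with unique trace.
\item There are a weakly dense simple C$^*$-algebra $A\subset M$ and finite rank projections $P_n\nearrow1$ such that $\|[P_n,a]\|\to0$ and $\Tr(P_na)/\Tr(P_n)\to\tau(a)$ for all $a\in A$.
\item There are a weakly dense Popa algebra $A\subset M$ and a u.c.p.\ map $B(L^2(M))\to M$ which is the identity on $A$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{B} gives (1) $\Longrightarrow$ (2). If $A$ is as in (2), then $\tau|_A$ is quasidiagonal by (F1), and $A$ contains no nonzero compact operator. So (3) and (4) follow from Proposition 3.3.2 and Theorem 3.1.6 of \cite{Br}. Each of (3) and (4) implies (1) by \cite[Theorem 6.3.1]{Br}.
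\end{proof}

Brown obtained the approximation in the next result for McDuff factors generated by an exact C$^*$-algebra \cite[Theorem 5.3.6]{Br}. It turns out to characterize weak exactness.

\begin{cor}
A II$_1$-factor $M$ is weakly exact if and only if there are a weakly dense C$^*$-algebra $A\subset M$ and finite dimensional unital subalgebras $F_n\subset B(L^2(M))$ such that $\operatorname{dist}(a,F_n)\to0$, in operator norm, for all $a\in A$.
\end{cor}

\begin{proof}
Dadarlat proved that such $F_n$ exist for any separable, exact, quasidiagonal $A\subset B(H)$ which contains no nonzero compact operator \cite{Da1}. If $M$ is weakly exact, Theorem \ref{C} provides such an $A$. Conversely, conditional expectations onto the $F_n$ converge to the inclusion of $A$ in the point-norm topology, so $A$ is exact by (F3).
\end{proof}

\begin{cor}
Let $\Gamma$ be a countably infinite i.c.c.\ group. Then $L(\Gamma)$ contains a weakly dense Popa algebra. This algebra can be chosen with unique trace if and only if $\Gamma$ is hyperlinear. It can be chosen exact if and only if $\Gamma$ is exact.
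\end{cor}

\begin{proof}
Combine Theorems \ref{A}, \ref{B} and \ref{C} with the fact that $\Gamma$ is exact if and only if $L(\Gamma)$ is weakly exact \cite{Oz1}.
\end{proof}

Both choices are available for $\mathbb F_\infty$ and for the property T group $SL(3,\mathbb Z)$, since these groups are residually finite and linear, and linear groups are exact \cite{GHW}. This settles the cases left open in \cite[Section 6.7, Question 3]{Br}. The two choices cannot be made at the same time, because an exact Popa algebra with unique trace always produces $R$ \cite[Theorem 5.3.2]{Br}.

\section{Questions}\label{sec:questions}

The conditions in Theorems \ref{A}--\ref{D} cannot be weakened, but our methods leave some refinements open.

\begin{enumerate}
\item Does every weakly exact II$_1$-factor contain a weakly dense exact Popa algebra which is tame, or which has at most two extreme traces? The rescaling in Section \ref{sec:exact} gives no control of the real rank or of the traces.

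\item Is there a single exact Popa algebra which is weakly dense in every weakly exact II$_1$-factor?

\item Does Theorem \ref{thm:simplex} hold without assuming that $B$ has real rank zero, if we do not ask that $A$ has real rank zero? That hypothesis was needed only to find an AF subalgebra through (F5).

\item The Popa algebras of \cite{BD} are finitely generated, and we have not shown this for ours. Can the algebras in Theorems \ref{A} and \ref{B} be chosen finitely generated while remaining tame?
\end{enumerate}

\end{document}
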